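# Straightening postsingularly bounded entire functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a straightening theorem for all transcendental entire functions with bounded postsingular set. On the set of points whose orbits stay in any given disc, such a function is hybrid conjugate to a polynomial with connected Julia set. No assumption is made on growth, on the number or recurrence of singular values, or on indifferent cycles.

We then show that *docility*, introduced by Alhamed, Rempe and Sixsmith as an analogue of local connectivity, is equivalent to local connectivity of the Julia set of this polynomial, provided that the function has locally bounded degree. This gives a transcendental version of the theorems of Yoccoz and Kozlovski–van Strien, and shows that every real cosine map is docile.

## 1. Introduction

Let $f$ be an entire function, with Fatou set $F(f)$ and Julia set $J(f)$. Its *singular set* $S(f)$ is the closure of the set of critical and finite asymptotic values. Its *postsingular set* $P(f)$ is the closure of the forward orbit of $S(f)$.

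A polynomial of degree $d\ge2$ has connected Julia set exactly when its postsingular set is bounded. If the Julia set is also locally connected, then the dynamics on it is a quotient of $z\mapsto z^d$ on the circle. Local connectivity is known for large classes of polynomials with recurrent critical points [KS, CST].

Now suppose that $f$ is transcendental and $P(f)$ is bounded; we call such a function *postsingularly bounded*. For small $\lambda>0$, the map $g(z)=f(\lambda z)$ is of disjoint type, and there is a natural bijection $\theta\colon I(g)\to I(f)$ between the escaping sets. Alhamed, Rempe and Sixsmith [ARS] call $f$ *docile* if $\theta$ extends continuously to $J(g)\cup\{\infty\}$.

Docility was proved for hyperbolic functions in [R1], for strongly subhyperbolic functions in [Mi], and for strongly geometrically finite functions in [ARS]. In all these cases $P(f)\cap J(f)$ is finite. Bergweiler and Rempe [BR, §8.8] propose going further by adapting the Yoccoz puzzle. Puzzles for certain cosine maps appear in [QW].

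Each of these results requires a polynomial argument to be carried out afresh. The straightening theorem of Douady and Hubbard [DH1] is not available, because the preimage of every large disc is connected and unbounded. Our main result is that a straightening exists nonetheless. Write $D_R=\{|z|<R\}$ and
$$X_R(f)=\{z : |f^n(z)|\le R\text{ for all }n\ge0\}.$$
Every compact forward-invariant set lies in some $X_R(f)$.

**Definition 1.1** (Straightening). Suppose that $P(f)\subset D_R$, and set $X=X_R(f)$. A *straightening* of $f$ at radius $R$ is a polynomial $p$ of degree at least two, together with a quasiconformal homeomorphism $\phi\colon\mathbb C\to\mathbb C$, such that:

(a) $\phi\circ f=p\circ\phi$ on $X$, and $\bar\partial\phi=0$ almost everywhere on $X$;

(b) $S(p)\subset\phi(S(f))$, and $\deg(p,\phi(x))=\deg(f,x)$ for $x\in X$;

(c) there is an open set $O\supset\phi(X\cap D_R)$ such that every $p$-orbit contained in $O\cup\phi(X)$ is contained in $\phi(X)$.

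By (a) and (b), $J(p)$ is connected. Condition (c) says that $p$ has no additional orbits near the copy of $X$.

**Theorem 1.2** (Straightening theorem). *Suppose that $f$ is a transcendental entire function with $P(f)\subset D_R$. Then $f$ has a straightening at radius $R$.*

*Remark.* The polynomial is not unique, and its degree depends on $R$. The closest earlier result that we know is due to Mukundan, Prochorov and Reinke [MPR]. They approximate a function with *finite* postsingular set by polynomials having the same dynamics on that finite set. Prochorov, Rempe and Waterman [PRW] raise the question of whether entire functions can have bounded-orbit dynamics that polynomials cannot. Theorem 1.2 shows that postsingularly bounded functions do not.

We say that $f$ has *locally bounded degree* if every point of $J(f)$ lies in an open disc $V$ such that $f$ maps the components of $f^{-1}(V)$ properly onto $V$, with uniformly bounded degree. When $S(f)$ is finite or $f$ is geometrically finite, this is the *bounded criticality* of [ARS]: there are no asymptotic values in $J(f)$, and the local degrees on $J(f)$ are bounded.

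**Theorem 1.3** (Docility and local connectivity). *Suppose that $f$ is postsingularly bounded, and let $p$ be any straightening of $f$. If $f$ is docile, then $J(p)$ is locally connected. If $f$ has locally bounded degree, then the converse also holds.*

The straightenings of a geometrically finite function are geometrically finite, so their Julia sets are locally connected [TY]. Hence Theorem 1.3 contains the main theorem of [ARS].

Kozlovski and van Strien [KS], extending Yoccoz's theorem, proved that a connected polynomial Julia set is locally connected if the polynomial has no indifferent cycles and is at most finitely renormalisable. Let us call $f$ *infinitely renormalisable* if all its straightenings are.

**Corollary 1.4** (A transcendental Yoccoz theorem). *Suppose that $f$ is postsingularly bounded and has locally bounded degree. If $f$ has no indifferent cycles and is not infinitely renormalisable, then $f$ is docile.*

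Infinitely renormalisable maps can also be treated. For instance, $a\cos z+b$ is docile for all real $a\neq0$ and $b$; see Example 9.1. We give two further consequences of Theorem 1.2, in which $S(f)$ may be infinite.

**Corollary 1.5** (Non-repelling cycles). *A postsingularly bounded function has only finitely many non-repelling cycles. Each of its Siegel discs is mapped conformally onto a polynomial Siegel disc by a quasiconformal homeomorphism of the plane.*

**Corollary 1.6** (Line fields). *If a postsingularly bounded function has an invariant line field on its Julia set, then so does each of its straightenings.*

The idea of the proof of Theorem 1.2 is as follows. We modify $f$ far from $X$ to obtain a quasiregular map of finite degree. Orbits may pass through the region of modification arbitrarily often, so we have no uniform bound on the dilatation of the iterates. We show instead that this dilatation is bounded *on average* over every Whitney square of $\mathbb C\setminus X$. The Reich–Strebel inequality then implies that Thurston's pullback iteration [DH2] stays bounded relative to $X$. A second area estimate shows that its limit points are fixed.

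### Structure

Section 2 extends a bounded piece of $f$ to a polynomial without creating new singular values. We construct the quasiregular model in Section 3, estimate its dilatation in Section 4, and prove Theorem 1.2 in Section 5. In Sections 6 and 7 we prove Theorem 1.3, by relating both docility and local connectivity to a single expansivity property. Section 8 contains the proofs of the corollaries, and Section 9 gives examples.

### Notation and terminology

We write $D(a,r)$ for the open disc of radius $r$ about $a$, and $|Y|$ for the area of a set $Y$. A continuum is *non-degenerate* if it is not a point. See [Be] for background on transcendental dynamics.

Throughout, $f$ is transcendental, $P(f)\subset D_R$ and $X=X_R(f)$. The set $X$ is compact and contains $P(f)$, so it has at least two points. Its complement is connected by the maximum principle.

Let $\mathbb H=\{\operatorname{Re}\zeta>\log R\}$. For $n\geq1$, every component of $f^{-n}(\{|w|>R\})$ is a universal cover of $\{|w|>R\}$; see [EL]. Hence
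$$\text{every branch of } f^{-n}\circ\exp \text{ is a univalent map } \mathbb H\to\mathbb C\setminus X. \tag{1.1}$$

## 2. Polynomial completions

For finite $S(f)$, approximations of the following kind are classical; compare [MPR].

**Proposition 2.1** (Completions). *For every $T>0$ there are a polynomial $q$ with $S(q)\subset S(f)$ and a univalent map $\psi\colon D_T\to\mathbb C$, with $\psi(0)=0$ and $\psi'(0)=1$, such that $f=q\circ\psi$ on $D_T$.*

*Proof.* An *$r$-completion* is a branched covering $\mathbb C\to\mathbb C$ of finite degree that agrees with $f$ on $D_r$. By uniformisation, it is a homeomorphism followed by a polynomial, and the homeomorphism is conformal on $D_r$. So it suffices to find a $T$-completion whose critical values lie in $S(f)$.

An $r$-completion exists for every $r$. Indeed, take polynomials $q_n\to f$ such that $q_n-f$ vanishes to order greater than $\deg(f,c)$ at each critical point $c\in D_{r+1}$ of $f$. For large $n$, the equation $q_n\circ\psi_n=f$ has a holomorphic solution close to the identity near $\overline{D_r}$. (Near a critical point, extract a root first.) Extend $\psi_n|_{\overline{D_r}}$ to a homeomorphism of the plane; then $q_n\circ\psi_n$ is an $r$-completion.

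**Claim.** *Let $V$ be a finite union of bounded Jordan domains with disjoint closures, each containing a marked point. Suppose that $r<r'$, and that every component of $f^{-1}(V)$ meeting $D_r$ is relatively compact in $D_{r'}$. Given an $r'$-completion $Q$, there is an $r$-completion each of whose critical values is a marked point, a point of $S(f)$, or a critical value of $Q$ outside $V$.*

*Proof of the claim.* Shrink $V$ slightly, keeping the marked points and the critical values of $Q$ that it contains, so that $\partial V$ contains no critical value of $Q$. The components of $Q^{-1}(V)$ are then Jordan domains with disjoint closures. Those that meet $D_r$ lie in $D_{r'}$, where $Q=f$; we leave $Q$ unchanged there. On each other component, replace $Q$ by a branched covering with the same boundary values, branched only over the marked point. $\triangle$

Cover the plane by open squares of side $3\delta$ centred at the points of $2\delta\mathbb Z[i]$. Keep those that meet $S(f)$, mark a point of $S(f)$ in each, and let $W$ be their union. The squares fall into four families, each with pairwise disjoint closures. If $\delta$ is small, the claim applies to each family with $(r,r')=(T+j,T+j+1)$, for $0\le j\le3$. Otherwise, letting $\delta\to0$, we would find a non-degenerate continuum on which $f$ is constant.

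Choose $\rho$ with $\overline W\cup f(\overline{D_T})\subset D_\rho$. Cover $\overline{D_\rho}\setminus W$ by discs $V_1,\dots,V_k$ that meet $W$ and whose closures avoid $S(f)$. Mark a point of $W$ in each. The components of $f^{-1}(V_i)$ are bounded, and only finitely many meet any given disc. So there are radii $r_0>\dots>r_k=T+4$ such that the claim applies to $V_i$ with $(r,r')=(r_i,r_{i-1})$.

Starting from an $r_0$-completion, apply the claim to $V_1,\dots,V_k$ in turn. All critical values in $\overline{D_\rho}$ now lie in $W$. Next apply it to the four families of squares. We obtain a $T$-completion whose critical values in $\overline{D_\rho}$ all lie in $S(f)$.

Finally, restrict this map to the component of the preimage of $D_\rho$ that contains $D_T$. Extend it to the exterior of that component as an unbranched covering of $\mathbb C\setminus D_\rho$. $\square$

By Koebe's theorem, $\psi\to\mathrm{id}$ and hence $q\to f$ locally uniformly as $T\to\infty$.

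## 3. Constructing the model

The construction depends on a large number $t$. In this section and the next, $C$ denotes positive constants independent of $t$.

Since $f$ is transcendental, we may assume that $\max_{|z|=t}|f(z)|>t^2$. Apply Proposition 2.1 with $T\geq t$ so large that $\psi(D_{t/2})\subset D_t$, that $d:=\deg q\ge2$, and that
$$M:=\max_{|z|=t}|q(z)|\ge t^2.$$
Since $S(q)\subset D_R$, the set $U=q^{-1}(D_M)$ is a Jordan domain, and $\operatorname{dist}(0,\partial U)=t$. Let $\chi\colon U\to D_c$ be the conformal isomorphism with $\chi(0)=0$ and $\chi'(0)=1$. Then $t\le c\le4t$, and
$$B:=q\circ\chi^{-1}\colon D_c\to D_M$$
is a rescaled Blaschke product of degree $d$.

The map $u=\chi\circ\psi$ is univalent on $D_{t/2}$, and $f=B\circ u$ there. Fix a smooth function $\upsilon$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For a small absolute constant $\eta$, put $s=\eta t$ and
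$$h(z)=z+\upsilon(|z|/s)\,(u(z)-z).$$
Koebe's theorem gives $|u'(z)-1|\le C|z|/t$ on $D_{t/4}$. So we may fix $\eta$ such that $\|Dh-\mathrm{Id}\|\le1/3$. Then $h$ is a diffeomorphism of $D_c$ with dilatation at most $2$ and Jacobian at least $4/9$.

Define $H=B\circ h$ on $\overline{D_c}$. Extend $H$ to a quasiregular covering $\{|z|\ge c\}\to\{|z|\ge M\}$ that is a monomial of modulus $M|z/c|^d$ for $|z|\ge2c$. For large $t$, this map has the following properties.

- $H=f$ on $D_s$, and $s>2R$.
- $H$ has degree $d$, and its critical values lie in $S(f)\subset X$.
- The dilatation of $H$ is at most $2$ on $A:=\{s\le|z|<c\}$.
- $|H(z)|\ge2|z|$ for $|z|\ge c$.

Let $K_1$ be the maximal dilatation of $H$, and let
$$N(z)=\#\{n\ge0 : H^n(z)\in A\}.$$
An orbit visits $\{c\le|z|<2c\}$ at most once. So the dilatation of every iterate $H^n$ is bounded almost everywhere by
$$\kappa:=K_12^{N}.\tag{3.1}$$

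## 4. Average dilatation

Decompose $\mathbb C\setminus X$ into *Whitney squares* $Q$, with disjoint interiors and
$$\operatorname{diam}Q\le\operatorname{dist}(Q,X)\le4\operatorname{diam}Q.$$
Let $\tilde Q$ be the concentric disc of radius $\operatorname{diam}Q$. These discs avoid $X$ and have bounded overlap.

**Proposition 4.1** (Bounded averages). *If $t$ is sufficiently large, then*
$$\sup_Q\frac1{|Q|}\int_Q\kappa^3<\infty.$$

Set $L=\log t$. For a measurable set $Y\subset A$, let $Y^*$ consist of those $z\in D_s$ whose $f$-orbit leaves $D_s$, and first does so at a point of $Y$. Note that $Y^*\cap X=\emptyset$.

**Lemma 4.2** (First entries). *For every Whitney square $Q$,*
$$|Y^*\cap Q|\le\frac CL\cdot\frac{|Y|}{t^2}\cdot|Q|.$$

*Proof.* Fix $w=e^\zeta\in A$, so that $\operatorname{Re}\zeta=L+O(1)$. The rectangle
$$\Sigma=\{\xi : 2L<\operatorname{Re}\xi<3L,\ |\operatorname{Im}(\xi-\zeta)|<\pi\}$$
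lies within hyperbolic distance $C$ of $\zeta$ in $\mathbb H$.

Consider the pairs $(z,n)$ with $z\in Q$, $n\ge1$, $f^n(z)=w$, and $f^j(z)\in D_s$ for $0\le j<n$. For each pair, let $\beta$ be the branch of $f^{-n}\circ\exp$ with $\beta(\zeta)=z$. By (1.1) and Koebe's theorem, for $\xi\in\Sigma$ and $0\le j<n$ we have
$$|f^j(\beta(\xi))-f^j(z)|\le C\operatorname{dist}(f^j(z),X),\qquad |\beta'(\xi)|\ge|\beta'(\zeta)|/C.$$

In particular, $\beta(\Sigma)$ lies within distance $C\operatorname{diam}Q$ of $Q$. Moreover, $|f^j|\le Ct<t^2$ on $\beta(\Sigma)$ for $j<n$, while $|f^n|>t^2$ there. So each point of $\beta(\Sigma)$ determines $n$. Since $\exp$ is injective on $\Sigma$, it also determines $\beta$. Hence the sets $\beta(\Sigma)$ are pairwise disjoint.

As $|\Sigma|=2\pi L$ and $\beta'(\zeta)=w/(f^n)'(z)$, comparing areas gives
$$\sum_{(z,n)}\frac1{|(f^n)'(z)|^2}\le\frac{C|Q|}{Lt^2}.$$
Now integrate over $w\in Y$. $\square$

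**Lemma 4.3** (Returns). *We have $|H^{-1}(Y\cup Y^*)|\le C|Y|/L$.*

*Proof.* This preimage lies in $D_c$. By the bound on the Jacobian of $h$, we may replace $H$ by $B$.

If $Q$ meets $D_s$, then $\tilde Q\subset D_M\setminus X$. So all branches of $B^{-1}$ are univalent on $\tilde Q$, and have bounded distortion on $Q$. By Lemma 4.2,
$$|B^{-1}(Y^*\cap Q)|\le\frac CL\cdot\frac{|Y|}{t^2}\cdot|B^{-1}(Q)|.$$
Summing over $Q$ and using $|D_c|\le Ct^2$, we obtain $|B^{-1}(Y^*)|\le C|Y|/L$.

To estimate $|B^{-1}(Y)|$, consider
$$m(\zeta)=\sum_{B(z)=e^\zeta}\left|\frac{e^\zeta}{B'(z)}\right|^2,\qquad\log R<\operatorname{Re}\zeta<\log M.$$
This function is subharmonic and $2\pi i$-periodic. Its integral over a period strip is at most $|D_c|$. If $e^\zeta\in A$, then $D(\zeta,L/2)$ lies in its domain and meets at most $L$ period strips. The mean value inequality gives $m(\zeta)\le Ct^2/L$. Therefore
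$$|B^{-1}(Y)|=\int_Y\frac{m(\log w)}{|w|^2}\le\frac{C|Y|}L.\qquad\square$$

*Proof of Proposition 4.1.* For $k\geq1$, let $A_k=\{z\in A:N(z)\ge k\}$. An orbit that leaves $D_c$ never returns, so
$$\{N\ge k\}=A_k\cup A_k^*,\qquad A_{k+1}\subset H^{-1}(A_k\cup A_k^*).$$
For large $t$, Lemma 4.3 gives $|A_{k+1}|\le|A_k|/16$, and hence $|A_k|\le Ct^216^{-k}$.

A Whitney square that meets $A$ has area at least $t^2/C$. Together with Lemma 4.2, this shows that
$$|\{N\ge k\}\cap Q|\le C\,16^{-k}|Q|$$
for every $Q$. Thus $\int_Q8^N\le C|Q|$, and the proposition follows from (3.1). $\square$

We fix such a value of $t$ from now on.

## 5. Straightening

Choose distinct points $x_0,x_1\in X$, and call a homeomorphism of $\mathbb C$ *normalised* if it fixes both. Let $\phi_n$ be the normalised quasiconformal map with the same Beltrami coefficient as $H^n$. It is conformal near $X$. The maps
$$\pi_n=H^n\circ\phi_n^{-1},\qquad p_n=\phi_n\circ H\circ\phi_{n+1}^{-1}$$
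are polynomials, and $S(\pi_n)\subset X$.

We use the following form of the Reich–Strebel inequality; see [GL, Chapter 4]. Suppose that $\varphi\colon\mathbb C\to\mathbb C$ is quasiconformal, with pointwise dilatation $K_\varphi$, and that $E$ is a finite set. Let $K^*$ be the dilatation of the extremal map isotopic to $\varphi$ relative to $E$. If $K^*>1$, then
$$K^*\le\int_{\mathbb C}K_\varphi\,|\omega|,\tag{5.1}$$
where $\omega$ is the initial quadratic differential of the extremal map, scaled so that $\int|\omega|=1$. This differential is holomorphic in $\mathbb C\setminus E$ and has at most simple poles.

**Proposition 5.1** (Bounded iteration). *There is $K\ge1$ with the following property. For every $n$, every finite $E\subset X$ and every $a\in\mathbb C$, the map $\phi_n$ is isotopic relative to $E\cup\{a\}$ to a $K$-quasiconformal map.*

*Proof.* Let $\omega$ be as above, for the set $E\cup\{a\}$. If $a\notin\tilde Q$, then the mean value inequality gives $|\omega|\le C|Q|^{-1}\int_{\tilde Q}|\omega|$ on $Q$. If $a\in\tilde Q$, we apply it to $(z-a)\omega$ and obtain
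$$|\omega(z)|\le\frac{C\operatorname{diam}Q}{|z-a|}\cdot\frac1{|Q|}\int_{\tilde Q}|\omega|,\qquad z\in Q.$$
The function $|z-a|^{-3/2}$ is locally integrable. So in both cases, Hölder's inequality and Proposition 4.1 give
$$\int_Q\kappa|\omega|\le C'\int_{\tilde Q}|\omega|,$$
with $C'$ independent of $Q$, $n$, $E$ and $a$. The discs $\tilde Q$ have bounded overlap, and $K_{\phi_n}=1$ on $X$. Summing over $Q$, we see that the right-hand side of (5.1) is uniformly bounded. $\square$

Let $\mathcal Q$ be the compact family of normalised $K$-quasiconformal maps. Letting $E$ increase to a dense subset of $X$, we find that
$$\text{for all }n\text{ and }a,\text{ some map in }\mathcal Q\text{ agrees with }\phi_n\text{ on }X\cup\{a\}.\tag{5.2}$$
In particular, the maps $\phi_n$ and $\phi_n^{-1}$ are locally uniformly bounded.

**Proposition 5.2** (Asymptotic invariance). *The maps $\phi_{n+1}\circ\phi_n^{-1}$ converge locally uniformly to the identity.*

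*Proof.* We have $\pi_{n+1}\circ(\phi_{n+1}\circ\phi_n^{-1})=H\circ\pi_n$. So these maps are normalised and $K_1$-quasiconformal, and they are conformal outside $\pi_n^{-1}(A')$, where $A'=\{s\le|z|\le2c\}$. It therefore suffices to show that $|\pi_n^{-1}(A')|\to0$.

By (5.2), we may choose a closed round annulus $W\subset\{|z|>R\}$ centred at $0$, and a compact set $W'\subset\{|z|\ge c\}$, such that
$$\phi_k^{-1}(\tau(W))\subset W'\qquad\text{for all }k\ge0\text{ and }\tau\in\mathcal Q.$$
Set $Y_n=\pi_n^{-1}(W)$. These sets lie in a fixed disc. Since $\pi_n$ is unbranched over $\{|z|>R\}$, Koebe's theorem gives $|\pi_n^{-1}(A')|\le C|Y_n|$, with $C$ independent of $n$. We shall prove that $|Y_n|\to0$.

Let $m\ge n$. The map $\Pi=\phi_{m-n}\circ H^n\circ\phi_m^{-1}$ is a polynomial, and
$$\Pi\circ(\phi_m\circ\phi_n^{-1})=\phi_{m-n}\circ\pi_n.$$
Let $E\subset X$ consist of $S(\pi_n)$, the points $x_0,x_1$, and their images under $H^n$. By Proposition 5.1, $\phi_{m-n}$ is isotopic relative to $E$ to some $\tau\in\mathcal Q$. Lifting the isotopy, we obtain $\tau_{n,m}\in\mathcal Q$ with $\Pi\circ\tau_{n,m}=\tau\circ\pi_n$. Hence
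$$\tau_{n,m}(Y_n)=\Pi^{-1}(\tau(W))\subset\phi_m(H^{-n}(W')).$$

The sets $H^{-n}(W')$ lie in a fixed disc. They have bounded overlap, because $|H(z)|\geq2|z|$ for $|z|\geq c$. Thus
$$\sum_{n=0}^m|\tau_{n,m}(Y_n)|$$
is bounded independently of $m$.

The inverses of the maps in $\mathcal Q$ are uniformly absolutely continuous with respect to area on bounded sets. So for every $\varepsilon>0$ there is $\delta>0$ such that $|Y_n|\ge\varepsilon$ implies $|\tau_{n,m}(Y_n)|\ge\delta$ for all $m\geq n$. By the bound on the sum, this occurs for only finitely many $n$. $\square$

*Proof of Theorem 1.2.* Choose $\tau_n\in\mathcal Q$ agreeing with $\phi_n$ on $X$. By (5.2), the polynomials $p_n$ are locally uniformly bounded, and they tend to infinity at infinity uniformly in $n$. So along a subsequence, $\tau_n\to\phi\in\mathcal Q$ and $p_n\to p$, where $p$ is a polynomial of degree $d$. We restrict $n$ to this subsequence. By Proposition 5.2,
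$$\phi_n\circ H\circ\phi_n^{-1}\to p\quad\text{locally uniformly}.\tag{5.3}$$
By (5.2) and the compactness of $\mathcal Q$, for every $x\in X$ and every sequence $(a_n)$,
$$a_n\to x\iff\phi_n(a_n)\to\phi(x).\tag{5.4}$$
The same holds along further subsequences. We now verify the conditions of Definition 1.1.

(a) The relation $\phi\circ f=p\circ\phi$ on $X$ follows from (5.3). Since $\tau_n=\phi_n$ on $X$, we have $\bar\partial\tau_n=\bar\partial\phi_n=0$ almost everywhere on $X$. The derivatives of $\tau_n$ converge weakly in $L^2_{\mathrm{loc}}$, so $\bar\partial\phi=0$ almost everywhere on $X$.

(b) We have $S(p_n)\subset\phi_n(S(f))$, and hence $S(p)\subset\phi(S(f))$. Counted with multiplicity, the critical points of $p$ are the limits of the points $\phi_{n+1}(a)$, where $a$ is a critical point of $H$. By Proposition 5.2 we may use $\phi_n(a)$ instead. By (5.4), such a limit equals $\phi(x)$, for $x\in X$, exactly when $a=x$. So the local degrees agree.

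(c) Let $O$ be the set of points that have a neighbourhood $V$ with $\phi_n^{-1}(V)\subset D_R$ for all large $n$. This set is open, and it contains $\phi(X\cap D_R)$ by (5.4).

Suppose that the $p$-orbit of $w$ lies in $O\cup\phi(X)$. Let $z$ be an accumulation point of $z_n=\phi_n^{-1}(w)$. By (5.3), $\phi_n(H^j(z_n))\to p^j(w)$ for every $j$. It follows that $|H^j(z)|\le R$, by the definition of $O$ if $p^j(w)\in O$, and by (5.4) otherwise. Hence $z\in X$, and $w=\phi(z)$ by (5.4). $\square$

## 6. Expansivity

In this section and the next, $(p,\phi)$ is any straightening of $f$. We treat $f$ and $p$ together, by letting $(G,\mathcal X,\mathcal P,\mathcal O)$ denote either
$$(f,\ X,\ P(f),\ D_R)\qquad\text{or}\qquad(p,\ \phi(X),\ \phi(P(f)),\ O).$$
In both cases $\mathcal P$ is compact, $P(G)\subset\mathcal P\subset\mathcal X\cap\mathcal O$, and
$$\text{every orbit in }\mathcal O\cup\mathcal X\text{ lies in }\mathcal X.\tag{6.1}$$
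Clearly $\operatorname{int}\mathcal X\subset F(G)$. Conversely, by (6.1) and equicontinuity,
$$\text{a point of }F(G)\text{ whose orbit is relatively compact in }\mathcal O\text{ lies in }\operatorname{int}\mathcal X.\tag{6.2}$$

**Definition 6.1** (Expansivity). A continuum is *exposed* if it is a Hausdorff limit of curves in $\mathbb C\setminus\mathcal X$. We call $G$ *externally expansive* if there is $\varepsilon_0>0$ with the following property. If $Z$ is an exposed continuum, and every $G^j(Z)$, $j\geq 0$, has diameter at most $\varepsilon_0$ and lies in the $\varepsilon_0$-neighbourhood of $\mathcal P$, then $Z$ is a point.

For small $\varepsilon_0$, such continua lie in $\mathcal X$ by (6.1). This gives the following.

**Observation 6.2.** *The function $f$ is externally expansive if and only if $p$ is.*

**Proposition 6.3.** *If $f$ is docile, then $f$ is externally expansive. If $J(p)$ is locally connected, then $p$ is externally expansive.*

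For polynomials, this is related to results on wandering continua and backward stability in [Le, BL, BO]. For the rest of the section we assume the relevant hypothesis on $G$.

If $G=f$, let $g$ and $\theta\colon J(g)\to J(f)$ be as in the introduction, and let $\Gamma_z$ be the component of $J(g)$ containing $z$. If $G=p$, let $g(z)=z^{\deg p}$ on $\{|z|\ge1\}$, let $\theta$ be the continuous extension of the inverse Böttcher map, and let $\Gamma_z$ be the radial half-line through $z$.

In both cases, $\theta$ is a proper semiconjugacy that maps $I(g)$ injectively into $I(G)$; see [ARS, Proposition 2.3]. So $\Lambda=\theta^{-1}(\mathcal X)$ is compact and forward-invariant, and
$$\theta(\Lambda)=\mathcal Y:=\mathcal X\cap J(G).$$
We use the following facts.

1. The map $g$ is locally uniformly expanding on $\Lambda$, in a suitable metric.
2. For $z\in\Lambda$, the set $\Gamma_z$ is closed, connected and unbounded, and $g$ maps it homeomorphically onto $\Gamma_{g(z)}$. Moreover, $\Gamma_z\setminus\{z\}\subset I(g)$.
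3. If $z_k\to z$ in $\Lambda$, then a bounded Hausdorff limit of subcontinua of $\Gamma_{z_k}$ containing $z_k$ lies in $\Gamma_z$.
4. There are an integer $m\ge2$ and an injection $\operatorname{ang}\colon\Lambda\to\mathbb R/\mathbb Z$ with $\operatorname{ang}\circ g=m\cdot\operatorname{ang}$. The cyclic order at infinity of pairwise disjoint sets $\theta(\Gamma_z)$ is that of their angles.

These are clear for $G=p$. For $G=f$, the first three are basic properties of disjoint-type functions; see [R2] and the proof of [ARS, Proposition 2.3].

For the fourth, recall that the components of $J(g)$ have distinct external addresses, whose lexicographic order gives their cyclic order at infinity [BeR, R2]. The map $\theta$ preserves this order. Indeed, on the points whose orbits stay sufficiently large it agrees with a quasiconformal map of the plane [R1], and for $z\in\Lambda$ these include all large points of $\Gamma_z$. Only finitely many fundamental domains meet $\Lambda$. Number them $1,\dots,m-2$ in order, and read each address as an expansion in base $m$.

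**Lemma 6.4** (Continua in $\mathcal Y$). *Suppose that $Z\subset\mathcal Y$ is a non-degenerate continuum.*

(a) *$Z$ is locally connected.*

(b) *Two of the sets $G^j(Z)$ intersect, and $\operatorname{diam}G^j(Z)\not\to0$.*

(c) *If $G^k(Z)\subset Z$, where $k\geq1$, then $G^k$ is not injective on any neighbourhood of $Z$.*

*Proof.* (a) Otherwise there is a closed round annulus containing infinitely many disjoint subcontinua $Z_k$ of $Z$, each meeting both boundary circles [Wh, Chapter I, §12]. Choose $z_k\in\Lambda$ such that $\theta(z_k)\in Z_k$ lies on the middle circle.

Fix a small $\rho>0$. By boundary bumping, there is a continuum $\Gamma'_k\subset\Gamma_{z_k}$ containing $z_k$ whose image under $\theta$ lies in $\overline{D(\theta(z_k),\rho)}$ and meets the boundary of this disc. Pass to a convergent subsequence. By facts 2 and 3, the limit of the sets $\theta(\Gamma'_k)$ contains an escaping point. Let $V$ be a small disc about this point, with closure inside the annulus and disjoint from $\mathcal X$.

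The continua $Z_k\cup\theta(\Gamma_k')$ are pairwise disjoint, and they meet $V$ for large $k$. So the annulus with $V$ removed contains three disjoint continua, each meeting all three boundary circles. This is impossible, as the graph $K_{3,3}$ is not planar.

(b) We use Kiwi's bound on wandering polygons ([Ki]; see also [Ch]). It states that if $\Theta\subset\mathbb R/\mathbb Z$ is finite, and the sets $m^j\Theta$, $j\geq0$, are pairwise disjoint, unlinked and of equal cardinality, then $\#\Theta\le m$.

Suppose that the sets $G^j(Z)$ are pairwise disjoint. As $Z$ is uncountable, we may choose $z_0,\dots,z_m\in\Lambda$ whose images under $\theta$ lie in $Z$ and have distinct grand orbits. The sets
$$G^j(Z)\cup\bigcup_{i=0}^m\theta(\Gamma_{g^j(z_i)}),\qquad j\ge0,$$
are closed, connected and pairwise disjoint. So the corresponding sets of angles are unlinked, which contradicts Kiwi's bound.

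Thus $G^j(Z)$ meets $G^{j+k}(Z)$ for some $k\geq1$ and all large $j$. The map $G^k$ has only finitely many fixed points in $\mathcal Y$. If the diameters tended to zero, then $G^{jk}(Z)$ would therefore converge to one of them.

An orbit in the Julia set that converges to a fixed point must land on it. This is clear for repelling and parabolic points, and is a theorem of Pérez-Marco [PM1] for Cremer points. So $Z$ would be countable, a contradiction.

(c) Suppose that $G^k$ is injective near $Z$. Then $g^k$ is injective on $\theta^{-1}(Z)$. Indeed, suppose that distinct points $z,z'$ of this set have the same image. By fact 2, there are distinct escaping points near $z$ and $z'$ with the same image under $g^k$. Their images under $\theta$ are distinct points near $Z$ that are identified by $G^k$.

A compact metric space with an injective, locally uniformly expanding self-map is finite. (Cover it by finitely many small sets; their iterated preimages still cover, and they shrink to points.) So $\theta^{-1}(Z)$ is finite, a contradiction. $\square$

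*Proof of Proposition 6.3.* For a component $Y$ of $\mathcal Y$, let $\hat Y$ be the union of $Y$ and its bounded complementary components. Then $\hat Y\setminus Y\subset\operatorname{int}\mathcal X\subset F(G)$, so the sets $\hat Y$ are pairwise disjoint. Only finitely many of them contain critical points. Choose $\varepsilon_0$ smaller than the diameter of each non-degenerate such set, and so small that the closed $\varepsilon_0$-neighbourhood of $\mathcal P$ lies in $\mathcal O$.

Suppose that $Z$ is as in Definition 6.1 but is non-degenerate. Let $\alpha_n\to Z$ be curves avoiding $\mathcal X$, and write $Z_j=G^j(Z)$. By (6.1) and (6.2), $Z\subset\mathcal Y$. By (6.1), for each $j$ the curve $G^j(\alpha_n)$ avoids $\mathcal X$ when $n$ is large.

Let $Y_j$ be the component of $\mathcal Y$ containing $Z_j$. Let $\Psi_j\colon\{|z|>1\}\to\mathbb C\setminus\hat Y_j$ be the normalised Riemann map. By Lemma 6.4(a), it extends continuously to the unit circle. After passing to a subsequence, $\Psi_j^{-1}(G^j(\alpha_n))$ converges for each $j$ to a continuum $I_j$ in the circle, with $\Psi_j(I_j)=Z_j$.

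**Claim.** *The map $T_j=\Psi_{j+1}^{-1}\circ G\circ\Psi_j$ extends analytically across $I_j$. It is an orientation-preserving local diffeomorphism of the circle there, and $T_j(I_j)=I_{j+1}$.*

*Proof of the claim.* Suppose that $x'$ is close to $x\in Z_j$ and that $G(x')\in Y_{j+1}$. By local connectivity, a small arc in $Y_{j+1}$ joins $G(x')$ to $G(x)$. It lifts to a small curve from $x'$ to $x$, which lies in $\mathcal Y$ by (6.1). So $x'\in Y_j$.

Hence $G\circ\Psi_j$ omits $Y_{j+1}$ on a connected one-sided neighbourhood of $I_j$. The image of this neighbourhood meets $G^{j+1}(\alpha_n)$ for large $n$, so it lies in $\mathbb C\setminus\hat Y_{j+1}$. Thus $T_j$ is defined there. Since $G(Y_j)\subset Y_{j+1}$, we have $|T_j|\to1$ at the circle. The claim follows by Schwarz reflection. $\triangle$

By Lemma 6.4(b), we may replace $Z$ by a forward image and assume that $Y_0=Y_k$ for some $k\geq1$. Composing the maps $T_j$, we obtain a self-map $T$ of $\mathcal I=\bigcup_jI_{jk}$ with $\Psi_0\circ T=G^k\circ\Psi_0$. As $\Psi_0$ is not constant on any arc, Lemma 6.4(b) also shows that
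$$\text{no arc in }\mathcal I\text{ has iterated images whose lengths tend to }0.\tag{6.3}$$

In particular, two of the sets $I_{jk}$ meet. Passing to another forward image and to a multiple of $k$, we may assume that $\mathcal I$ is connected.

No iterate of $T$ maps a proper subinterval of the circle into itself. Such a map would be increasing and different from the identity, so the arc between a non-fixed point and its image would violate (6.3).

Hence $\mathcal I$ is the whole circle, and each $T_j$ is a covering of the circle. So $G$ maps a Jordan neighbourhood of $\hat Y_j$ properly onto one of $\hat Y_{j+1}$, with the same degree as $T_j$. By Lemma 6.4(c), $\deg T\ge2$, and some $\hat Y_j$ contains a critical point.

The covering $T$ is monotonically semiconjugate to $z\mapsto z^{\deg T}$. A non-degenerate fibre of the semiconjugacy would either have pairwise disjoint images or be mapped into a periodic fibre. We have excluded both, so the semiconjugacy is a conjugacy.

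Therefore $I_j$ is the whole circle, and $Z_j=Y_j$, for all large $j$. The sequence $(Y_j)$ is periodic, so this contradicts the choice of $\varepsilon_0$. $\square$

## 7. Docility

We now assume that $G$ is externally expansive and, if $G=f$, that $f$ has locally bounded degree. We use the metric $\sigma=|dz|/(1+|z|)$.

A curve is *admissible* if it avoids $\mathcal X$. When $G=p$, we also require it to lie in a fixed large disc $\Delta$ with $p^{-1}(\Delta)\subset\Delta$. A *pullback of order $n$* of a curve $\alpha$ is a curve $\tilde\alpha$ with $G^n\circ\tilde\alpha=\alpha$. Pullbacks of admissible curves are admissible.

**Lemma 7.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that, if $\alpha$ is admissible and $\operatorname{diam}_\sigma\alpha\le\delta$, then its pullbacks of order one have $\sigma$-diameter at most $\varepsilon$.*

*Proof.* This is clear for $p$, so let $G=f$. By (6.2), the singular values outside $\operatorname{int}X$ lie in $J(f)$. Since $S(f)$ is compact, there are $\rho>0$ and $k$ with the following property. For every $w\notin\operatorname{int}X$, the function $f$ maps each component $U$ of the preimage of $V=D(w,\rho(1+|w|))$ properly onto $V$, with degree at most $k$.

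Fix $a,b$ with $f(a)\ne f(b)$. If $\rho$ is small, then $U$ omits $a$ or $b$. As $U$ is simply connected, its hyperbolic metric is at least a fixed multiple of $\sigma$.

In conformal coordinates, $f\colon U\to V$ is a Blaschke product of degree at most $k$. So a connected set whose image is hyperbolically small is itself hyperbolically small, uniformly. The lemma follows. $\square$

**Lemma 7.2.** *There is $\varepsilon_1>0$ such that for every $\varepsilon>0$ there is $n$ with the following property. If $G^n(\alpha)$ is admissible and $\operatorname{diam}_\sigma G^j(\alpha)\le\varepsilon_1$ for $0\le j\le n$, then $\operatorname{diam}_\sigma\alpha\le\varepsilon$.*

*Proof.* Choose $\varepsilon_1$ so small that every set of $\sigma$-diameter at most $\varepsilon_1$ satisfies one of the following.

(i) It lies in the $\varepsilon_0$-neighbourhood of $\mathcal P$ and has diameter at most $\varepsilon_0$.

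(ii) It lies in $D(w,r/2)$ for one of its points $w$, where $r=\operatorname{dist}(w,\mathcal P)$.

Suppose that for some $\varepsilon$ there is a counterexample $\alpha_n$ for every $n$. For fixed $j\ge1$, the curves $G^j(\alpha_n)$ stay bounded as $n\to\infty$. This is clear for $p$. For $f$, recall that $\|Df(z)\|_\sigma\to\infty$ as $f(z)\to\infty$ [EL, Lemma 1]. So otherwise $\operatorname{diam}_\sigma f^{j-1}(\alpha_n)\to0$ along a subsequence, contrary to Lemma 7.1.

We may thus assume that $G(\alpha_n)$ converges to a continuum $Z$, which is non-degenerate by Lemma 7.1. Each $Z_j=G^j(Z)$ is exposed and has $\sigma$-diameter at most $\varepsilon_1$. By external expansivity, (ii) holds for infinitely many $Z_j$.

Suppose first that the sequence $(Z_j)$ is unbounded, so that $G=f$. Then $Z$ is the image, under maps as in (1.1), of subsets of $\mathbb H$ of arbitrarily small hyperbolic diameter. By Koebe's theorem, $Z$ is a point, a contradiction.

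So the sequence is bounded. When (ii) holds for $Z_j$, a branch of $G^{-j}$ on $D(w,r)$ takes $Z_j$ to $Z$. By Koebe's theorem, its image contains a neighbourhood of $Z$ that is independent of $j$. Infinitely many iterates are uniformly bounded there, so $Z\subset F(G)$.

A bounded orbit in $F(G)$ either converges to $P(G)$ or enters a Siegel disc, whose boundary lies in $P(G)$; see [Be], and [Ba] for wandering domains. In either case it enters $\operatorname{int}\mathcal X$, by (6.2) or because $\mathbb C\setminus\mathcal X$ is connected. This is impossible, as the sets $Z_j$ are exposed. $\square$

**Proposition 7.3** (Uniform shrinking). *There is $\delta>0$ such that, for admissible curves of $\sigma$-diameter at most $\delta$, the $\sigma$-diameters of the pullbacks of order $n$ tend to zero uniformly as $n\to\infty$.*

*Proof.* Let $\varepsilon_2$ be given by Lemma 7.1 for $\varepsilon=\varepsilon_1$, and let $n_0$ be given by Lemma 7.2 for $\varepsilon=\varepsilon_2$. By Lemma 7.1, choose $\delta$ such that the pullbacks of order at most $n_0$ have diameter at most $\varepsilon_1$.

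Suppose that this bound holds up to order $n\ge n_0$. Then the pullbacks of order $n$ have diameter at most $\varepsilon_2$, so the bound holds for order $n+1$. By induction it holds for all orders. Now apply Lemma 7.2 with arbitrary $\varepsilon$. $\square$

**Proposition 7.4.** *If $G=f$, then $f$ is docile. If $G=p$, then $J(p)$ is locally connected.*

*Proof.* We define a family $\mathcal R$ of curves $\gamma\colon[0,\infty)\to\mathbb C$. For $G=p$, take the external rays, parametrised so that $\gamma(t)$ has potential $(\deg p)^{-t}$. For $G=f$, take the curves $t\mapsto\theta^t(z)$, $z\in J(g)$, from [ARS, Section 2], with the inner radius in that construction chosen larger than $R$. Such a curve begins with the segment from $z$ to $\lambda z$, which avoids $\overline{D_R}$, and satisfies $f(\theta^{t+1}(z))=\theta^t(g(z))$.

In both cases, the curves $\gamma|_{[0,1]}$ are admissible and have uniformly bounded $\sigma$-length. Moreover, if $\gamma\in\mathcal R$, then $t\mapsto G(\gamma(t+1))$ belongs to $\mathcal R$.

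Let $\ell(\alpha)$ be the least number of consecutive pieces of $\sigma$-diameter at most $\delta$ into which a curve $\alpha$ can be cut. Put
$$\ell_n=\sup_{\gamma\in\mathcal R}\ell(\gamma|_{[0,n]}).$$
This is finite by Lemma 7.1. Choose $k$ such that the pullbacks of order $k$ in Proposition 7.3 have diameter at most $\delta/2$. Joining these pullbacks in consecutive pairs gives
$$\ell_{n+k}\le\ell_k+\lceil\ell_n/2\rceil.$$
Hence the sequence $(\ell_n)$ is bounded.

For $n'>n$, the curve $\gamma|_{[n,n']}$ therefore consists of boundedly many pullbacks of order $n$ of admissible curves of diameter at most $\delta$. By Proposition 7.3, $\gamma(t)$ converges as $t\to\infty$, uniformly over $\mathcal R$.

For $G=p$, the inverse Böttcher map thus extends continuously to the circle, and $J(p)$ is locally connected. For $G=f$, the maps $\theta^n$ converge uniformly in the spherical metric, and $f$ is docile by [ARS, Observation 2.4]. $\square$

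*Proof of Theorem 1.3.* Each implication follows by applying Proposition 6.3, Observation 6.2 and Proposition 7.4 in turn. $\square$

## 8. Cycles and line fields

Let $(p,\phi)$ be a straightening of $f$.

**Lemma 8.1.** *The map $\phi$ gives a bijection between the non-repelling cycles of $f$ and those of $p$, under which indifferent cycles correspond to indifferent cycles.*

*Proof.* Let $\hat P\subset X\cap D_R$ be the union of $P(f)$ and its bounded complementary components. Attracting, parabolic and Cremer cycles lie in the postsingular set, as do the boundaries of Siegel discs. So all non-repelling cycles and Siegel discs of $f$ lie in $\hat P$, and those of $p$ lie in $\phi(\hat P)$.

A cycle is repelling if and only if it has a neighbourhood containing no other forward orbit; for Cremer cycles this uses [PM2]. By (6.1), this property holds for a cycle in $\hat P$ if and only if it holds for its image under $\phi$.

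Finally, an attracting cycle of either map lies in $\operatorname{int}\mathcal X$ by (6.2). The conjugacy is conformal there, so it preserves the multiplier. $\square$

*Proof of Corollary 1.4.* Choose a straightening $p$ that is at most finitely renormalisable. By Lemma 8.1, it has no indifferent cycles. So $J(p)$ is locally connected by [KS], and Theorem 1.3 applies. $\square$

*Proof of Corollary 1.5.* A polynomial has finitely many non-repelling cycles, so the first claim follows from Lemma 8.1. A Siegel disc $U$ of $f$ lies in $\operatorname{int}X$, so $\phi$ maps it conformally into a Siegel disc $U'$ of $p$. Since $U'\subset\phi(\hat P)$, we have $\phi^{-1}(U')\subset\operatorname{int}X\subset F(f)$. Hence $\phi(U)=U'$. $\square$

*Proof of Corollary 1.6.* Let $E\subset J(f)$ be the support of the line field. The function $f$ has no invariant line field on its escaping set [R1] or on its radial Julia set [RS, MR]. So almost every $z\in E$ has a non-escaping orbit that accumulates only on $P(f)\cup\{\infty\}$. Since $f$ is bounded near $P(f)$, such an orbit converges to $P(f)$.

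Hence the set $E'$ of points of $E$ whose orbits are relatively compact in $D_R$ has positive area. By (6.2), $\phi(E')\subset J(p)$. The quasiconformal conjugacy $\phi$ carries the line field to a $p$-invariant line field on the forward-invariant set $\phi(E')$. We extend it to the iterated preimages of this set by pulling back. $\square$

## 9. Examples

Our first example includes maps with recurrent critical points and infinitely renormalisable maps.

**Example 9.1.** *For all real $a\ne0$ and $b$, the function $f(z)=a\cos z+b$ is docile.*

*Proof.* We have $S(f)=\{b\pm a\}$ and $P(f)\subset[b-|a|,b+|a|]$. There are no asymptotic values and all critical points are simple, so $f$ has locally bounded degree.

Let $n$ be a large multiple of $4$, and let $T_n$ be the Chebyshev polynomial of degree $n$. In Proposition 2.1 we may take
$$q(z)=a\,T_n(z/n)+b,\qquad\psi(z)=n\sin(z/n).$$
The model $H$ can then be chosen to commute with complex conjugation, and its critical points are real. If $x_0$ and $x_1$ are real, the polynomials constructed in Section 5 are real with real critical points, and so is their limit $p$.

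The Julia set of a real polynomial with real critical points is locally connected whenever it is connected [CST, Theorem 1.4]. So $f$ is docile by Theorem 1.3. $\square$

The second example shows that the degree hypothesis in Theorem 1.3 cannot be omitted.

**Example 9.2.** *Every straightening of $f(z)=ze^z$ has locally connected Julia set, but $f$ is not docile.*

*Proof.* By [ARS, Section 11], $f$ is geometrically finite and not docile. A critical value of a straightening is either the fixed point $\phi(0)$ or the point $\phi(-1/e)$, which lies in the Fatou set by (6.2). So the straightening is geometrically finite, and its Julia set is locally connected [TY]. $\square$
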